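\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Controllability of NLS in short time]{Global exact controllability of nonlinear Schr\"odinger equations in arbitrarily short time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the nonlinear Schr\"odinger equation on any flat torus of dimension $d\ge2$ is globally exactly controllable in arbitrarily short time. Any state in $H^s$, $s>d/2$, can be joined to any other, in any prescribed time, by a force supported in any prescribed nonempty open set. The nonlinearity is cubic or a gauge invariant polynomial of higher degree, and it may be focusing or energy supercritical. The same holds on $\R^d$ with a periodic control set, and in bounded domains with control on the whole boundary.
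\end{abstract}

\maketitle

\section{Introduction}

Can a localized force move a large solution of the nonlinear Schr\"odinger equation to a prescribed state in a prescribed short time? The linear equation suggests that it can, since it has infinite speed of propagation. The known results for the nonlinear equation, however, require either small data or a long time. We answer the question affirmatively on all flat tori of dimension at least two, and on Euclidean space.

Let $d\ge2$ and let $\Lambda\subset\R^d$ be a lattice of full rank. Let $M$ be either the torus $\R^d/\Lambda$ or $\R^d$. Let $\omega\subset M$ be open and nonempty, and assume that it is $\Lambda$-periodic if $M=\R^d$. We consider
\begin{equation}\label{nls}
i\partial_tu+\Delta u=f(u)+h,\qquad h=0\ \text{ outside }\omega,
\end{equation}
where
\begin{equation}\label{f}
f(u)=\sum_{j=1}^m\kappa_j|u|^{2j}u,\qquad m\ge1,\quad\kappa_j\in\C,\quad\kappa_m\ne0.
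\end{equation}
The main examples are $f(u)=\pm|u|^2u$.

Fix $s>d/2$. A \emph{trajectory} on $[0,T]$ is a function $u\in C([0,T];H^s(M))$ that solves \eqref{nls} for some control $h\in L^\infty(0,T;H^s(M))$. Since $H^s$ is an algebra, $u$ is determined by $u(0)$ and $h$. The equation is \emph{globally exactly controllable} in time $T$ if any two elements of $H^s$ are the endpoints of a trajectory on $[0,T]$. It is \emph{locally} exactly controllable if this holds for all sufficiently small elements.

For $f=0$ the theory is well developed. Lebeau \cite{Le} proved controllability in any time under the geometric control condition, which asks that every ray meet $\omega$. On tori this condition is not needed, by the work of Jaffard \cite{Ja} and Komornik \cite{Ko}; see also \cite{BZ,AM}, and \cite{Ta} for periodic subsets of $\R^d$. Perturbation of the linear results gives local exact controllability of \eqref{nls}. This was done by Illner, Lange and Teismann \cite{ILT} on the circle, and by Rosier and Zhang \cite{RZ1,RZ2} in bounded domains and on tori of any dimension.

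Large data were treated by Dehman, G\'erard and Lebeau \cite{DGL} for defocusing equations on compact surfaces, and by Laurent \cite{L1,L2} in dimension one and on certain three dimensional manifolds. These authors first damp the solution until it is small, and then apply a local result. The time therefore depends on the size of the data, and in dimensions two and three the control set is subject to geometric conditions. Whether global controllability holds in arbitrarily short time is a long standing question; see the survey \cite{L3}. The obstacle is that the cost of linear control grows rapidly as $T\to0$. The nonlinearity does not become a perturbation when the time is shortened.

Our result is the following.

\begin{thm}\label{main}
Let $M$, $\omega$ and $f$ be as above, and let $s>d/2$. For every $T>0$ and all $u_0,u_1\in H^s(M)$ there is a trajectory $u$ of \eqref{nls} on $[0,T]$ with
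$$u(0)=u_0,\qquad u(T)=u_1.$$
\end{thm}

No condition is placed on the rays, on the sign of $f$, or on its degree, and no derivatives are lost. In particular, a solution that would blow up can be brought to rest before it does, by acting far from the singularity. To our knowledge, the theorem is new for every $d\ge2$ already for the defocusing cubic equation, and for general $f$ and $\omega$ it is new even if $T$ may depend on the data.

Given a bounded open set $\Omega\subset\R^d$, let $H^s(\Omega)$ be the space of restrictions to $\Omega$ of functions in $H^s(\R^d)$. If $\Lambda$ is coarse enough, there is a periodic $\omega$ that does not meet $\overline\Omega$. Extending the data to $\R^d$ and restricting the trajectory, we obtain controllability from the boundary.

\begin{cor}
For every $T>0$ and all $u_0,u_1\in H^s(\Omega)$, the equation $i\partial_tu+\Delta u=f(u)$ has a solution $u\in C([0,T];H^s(\Omega))$ with $u(0)=u_0$ and $u(T)=u_1$. The control is the trace of $u$ on $\partial\Omega$.
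\end{cor}

In the proof, the nonlinearity carries the control out of $\omega$. A wave of frequency $N\gg1$ that travels in an irrational direction reaches $\omega$ within time $O(1/N)$, so it can be created and absorbed almost instantly. We create three such waves, with large amplitude and with wave vectors $\xi_1$, $\xi_2$, $\xi_1+\xi_2$, where $\xi_1\cdot\xi_2=O(1)$. Their interaction is resonant with the zero frequency, and it acts as a slowly varying force that is not confined to $\omega$. Accordingly, we write the profile of the solution as
$$a+V_0+W.$$
Here $a$ consists of the three waves, $V_0$ does not oscillate, and $W$ contains the remaining harmonics. When $a$ has been switched off, $V_0$ has moved by a prescribed amount. It remains to show that $W$ is then negligible in $H^s$, which requires it to be $o(N^{-s})$ in $L^2$. We achieve this by damping finitely many harmonics in $\omega$ at the rate $N$. The others can be reached only through a long chain of damped ones, and each link of the chain gains a factor $1/N$.

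Several of these ingredients have a history. Large high frequency waves were used to generate a low mode in short time by Bourgain and Pavlovi\'c \cite{BP} for the Navier--Stokes equations, and by Carles, Dumas and Sparber \cite{CDS} for Schr\"odinger equations, in both cases to prove norm inflation. The resonance above is the one in \cite{CDS}. In control theory, large auxiliary trajectories are the basis of Coron's return method \cite{Co} and of the method of Agrachev and Sarychev \cite{AS}. Sarychev \cite{Sa} used resonant rectangles to obtain approximate controllability of the cubic equation on the two dimensional torus, with forces that consist of a few Fourier modes and hence act on the whole torus. For approximate controllability in short time by means of potentials, see \cite{CXZ,DN}. We also use profile equations in the style of Joly, M\'etivier and Rauch \cite{JMR}, and the regularization argument of Bona and Smith \cite{BS}.

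Our argument does not cover curved manifolds or exponents $s\le d/2$, and we do not estimate the size of the control.

\subsection*{Organization of the paper}
Section \ref{prel} fixes the notation, states the results of Kahane and Margulis that we need, and treats small data. Theorem \ref{main} is proved in Section \ref{pr}.

\section{Preliminaries}\label{prel}

\subsection{Notation}
We write $X\lesssim Y$ if $X\le CY$ for a constant $C$. Constants never depend on the frequency parameter $N$. The norm of $L^2(M)$ is $\|\cdot\|$, and $\Pi_\lambda$ is the Fourier projection on $\{|\xi|\le\lambda\}$. The dual lattice is $\Lambda^*=\{k:k\cdot\Lambda\subset2\pi\Z\}$. We put $p=2m+1$ and fix an integer $J>s$. Note that $J\ge2$.

Sets and functions on the torus are identified with periodic ones on $\R^d$. We fix a nonempty periodic open set $\omega'$ at positive distance from the complement of $\omega$. We also fix a smooth periodic function $\chi\ge0$ that is supported in $\omega'$ and has mean value $3$.

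\subsection{The results of Kahane and Margulis}
A set $S\subset\R^n$ is $\gamma$-separated if distinct points of $S$ are at distance at least $\gamma>0$. For such a set, let $r(S)$ be the infimum of the radii $r$ for which there is a constant $C$ such that
$$\sum_{\sigma\in S}|c_\sigma|^2\le C\int_{|y|<r}\Big|\sum_{\sigma\in S}c_\sigma e^{i\sigma\cdot y}\Big|^2dy$$
for all finitely supported $(c_\sigma)$. The center of the ball is irrelevant. The following is due to Kahane \cite{Ka}; see also \cite[Chapter 8]{TW}.

\begin{thm}\label{kahane}
If $S$ is $\gamma$-separated, then $r(S)\le C_n/\gamma$. If $S\cup S'$ is $\gamma$-separated for some $\gamma>0$, then $r(S\cup S')\le r(S)+r(S')$.
\end{thm}

In particular $r(S)=0$ for finite $S$.

A general lattice need not contain orthogonal vectors. As a substitute we use the non-divergence theorem of Margulis \cite{Ma}.

\begin{thm}\label{margulis}
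Let $Q$ be a nilpotent real $n\times n$ matrix and $\Gamma\subset\R^n$ a lattice of full rank. There is a sequence $t_j\to+\infty$ such that the lattices $e^{-t_jQ}\Gamma$ stay in a compact subset of the space of lattices.
\end{thm}

Consequently there is $R_0$ such that every ball of radius $R_0$ meets each of these lattices.

\subsection{Small data}
The two lemmas below are essentially known; see \cite{Ja,Ko,Ta,RZ2}. We include proofs because we need them for an arbitrary lattice. The first proof is the argument of Jaffard and Komornik.

\begin{lem}\label{obs}
For every $T>0$ there is $c>0$ such that
$$\int_0^T\!\!\int_M\chi\,|e^{it\Delta}v|^2\,dx\,dt\ge c\|v\|^2\qquad\text{for all }v\in L^2(M).$$
\end{lem}

\begin{proof}
For $E\subset\Lambda^*$ put $\widetilde E=\{(k,-|k|^2):k\in E\}$. For a subspace $F\subset\R^d$ and $R\ge0$ put $E(F,R)=\{k\in\Lambda^*:\operatorname{dist}(k,F)\le R\}$. We show by induction on $\dim F$ that $r(\widetilde{E(F,R)})=0$ for all $R$. If $F=\{0\}$, the set is finite.

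Let $\dim F\ge1$. Using the cosets of a sublattice, split $E(F,R)$ into $n$ classes, in each of which distinct points are more than $2R$ apart. Let $\gamma>0$. Suppose that $k$ and $k+\eta$ are distinct points of one class whose images in $\R^{d+1}$ are within $\gamma$ of each other. Then $|\eta|\le\gamma$ and $|k\cdot\eta|\le\gamma+\gamma^2$. The component of $\eta$ orthogonal to $F$ has length at most $2R<|\eta|$, so $\eta$ is not orthogonal to $F$. Hence $k\in E(F\cap\eta^\perp,R')$ for some $R'$ independent of $k$, and $\dim(F\cap\eta^\perp)<\dim F$.

There are finitely many such $\eta$. After we remove the corresponding sets, the image of each class is $\gamma$-separated. Theorem \ref{kahane} and the induction hypothesis give $r(\widetilde{E(F,R)})\le nC_{d+1}/\gamma$. Since $n$ does not depend on $\gamma$, the induction is complete.

The case $F=\R^d$ shows that
\begin{equation}\label{ball}
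\|v\|_{L^2(\R^d/\Lambda)}^2\le C_{\mathcal O}\iint_{\mathcal O}|e^{it\Delta}v|^2\,dx\,dt
\end{equation}
for all periodic $v$ and every ball $\mathcal O\subset\R^{d+1}$. This proves the lemma on the torus.

On $\R^d$, use the Floquet decomposition $v=\int e^{i\theta\cdot x}v_\theta\,d\theta$. Here $v_\theta$ is periodic and $\theta$ ranges over a bounded fundamental domain of $\Lambda^*$. Up to constant factors, $\|v\|^2$ equals $\int\|v_\theta\|^2_{L^2(\R^d/\Lambda)}\,d\theta$, and the integral in the lemma equals
$$\int\!\!\int_0^T\!\!\int_{\R^d/\Lambda}\chi(x+2t\theta)\,|e^{it\Delta}v_\theta(x)|^2\,dx\,dt\,d\theta.$$
On a small ball $\mathcal O$ close to $t=0$, the weight is bounded below uniformly in $\theta$. Now apply \eqref{ball}.
\end{proof}

\begin{lem}\label{local}
For every $T>0$ there is $\delta(T)>0$ such that any $u_0$ with $\|u_0\|_{H^s}<\delta(T)$ can be joined to $0$ by a trajectory on $[0,T]$.
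\end{lem}

\begin{proof}
By Lemma \ref{obs}, the operator $\cG=\int_0^Te^{-it\Delta}\chi e^{it\Delta}dt$ is invertible on $L^2$. Let $S_y$ be translation by $y$. The operator $S_y\cG S_{-y}$ is obtained from $\cG$ by translating $\chi$, so it is a smooth function of $y$ in the operator norm. The same is then true of its inverse $S_y\cG^{-1}S_{-y}$. Differentiating
$$S_y\cG^{-1}w=(S_y\cG^{-1}S_{-y})S_yw$$
in $y$ shows that $\cG^{-1}$ is bounded on $H^n$ for all integers $n\ge0$. By interpolation it is bounded on $H^s$.

For $u\in C([0,T];H^s)$ define
\begin{align*}
h[u](t)&=-\chi e^{it\Delta}\cG^{-1}\Big(iu_0+\int_0^Te^{-it'\Delta}f(u)\,dt'\Big),\\
\Phi(u)(t)&=e^{it\Delta}u_0-i\int_0^te^{i(t-t')\Delta}\big(f(u)+h[u]\big)\,dt'.
\end{align*}
Then $\Phi(u)(T)=0$. Since $f$ vanishes to third order at $0$, the map $\Phi$ is a contraction of a small ball in $C([0,T];H^s)$ when $u_0$ is small. Its fixed point is the required trajectory.
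\end{proof}

\section{Proof of Theorem \ref{main}}\label{pr}

The main step is to add a fixed function to an arbitrary state.

\begin{prop}\label{kick}
Let $B\subset\R^d$ be a closed ball. There is a smooth function $G\ge0$ on $M$ with the following properties.
\begin{enumerate}
\item If $M$ is a torus, $G$ is a positive constant. If $M=\R^d$, then $G$ has compact support and is positive on $B$.
\item For all $v\in H^s$, $z\in\C$ and $\eps>0$ there are $\tau\in(0,\eps)$ and a trajectory $u$ on $[0,\tau]$, with control vanishing outside $\omega'$, such that
$$u(0)=v,\qquad\|u(\tau)-v-zG\|_{H^s}<\eps.$$
\end{enumerate}
\end{prop}

We prove this in Sections \ref{waves}--\ref{harm} and deduce the theorem in Section \ref{end}. There are two large parameters. The amplitude $A$ is chosen first, and then the frequency $N$ tends to infinity along a sequence.

\subsection{Choice of the waves}\label{waves}
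For $\mu\in\Z^2$ let $|\mu|=\max(|\mu_1|,|\mu_2|)$. Choose orthonormal vectors $e_1,e_2\in\R^d$ such that the vectors $e_\mu=\mu_1e_1+\mu_2e_2$ satisfy
\begin{equation}\label{irr}
e_\mu\cdot k\ne0\qquad\text{for all }\mu\in\Z^2\setminus\{0\},\ k\in\Lambda^*\setminus\{0\}.
\end{equation}
Almost every orthonormal pair has this property.

\begin{lem}\label{freq}
For $N$ in a sequence tending to infinity there are $\xi_1,\xi_2\in\Lambda^*$ such that
\begin{equation}\label{xi}
\xi_1/N\to e_1,\qquad\xi_2/N\to e_2,\qquad|\xi_1\cdot\xi_2|\lesssim1.
\end{equation}
\end{lem}

\begin{proof}
Consider the symmetric form $[(x,y),(x',y')]=x\cdot y'+x'\cdot y$ on $\R^d\times\R^d$. Put
$$\mathbf n=(e_1,e_2),\qquad\mathbf w=2^{-1/2}(e_1+e_2,-e_1-e_2).$$
Then $[\mathbf n,\mathbf n]=[\mathbf n,\mathbf w]=0$ and $[\mathbf w,\mathbf w]=-2$. The map $Q\mathbf v=[\mathbf v,\mathbf n]\mathbf w-[\mathbf v,\mathbf w]\mathbf n$ is skew for this form, and $Q^2\mathbf v=2[\mathbf v,\mathbf n]\mathbf n$, $Q^3=0$. Therefore
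$$e^{tQ}\mathbf v=\mathbf v+tQ\mathbf v+t^2[\mathbf v,\mathbf n]\mathbf n,$$
and $e^{tQ}$ preserves the form.

Apply Theorem \ref{margulis} to $\Gamma=\Lambda^*\times\Lambda^*$. It gives a bounded sequence $\mathbf v_j\in e^{-t_jQ}\Gamma$ with $[\mathbf v_j,\mathbf n]\ge1$. Take $(\xi_1,\xi_2)=e^{t_jQ}\mathbf v_j$ and $N=t_j^2[\mathbf v_j,\mathbf n]$. Then $(\xi_1,\xi_2)/N\to\mathbf n$, and $2\xi_1\cdot\xi_2=[\mathbf v_j,\mathbf v_j]$ is bounded.
\end{proof}

On the torus we take $\xi_1,\xi_2$ from Lemma \ref{freq}. On $\R^d$ we take $\xi_j=Ne_j$. In both cases \eqref{xi} holds. Put
\begin{align*}
\xi_\mu&=\mu_1\xi_1+\mu_2\xi_2,\\
\phi_\mu&=\xi_\mu\cdot x-(\mu_1|\xi_1|^2+\mu_2|\xi_2|^2)t,\\
q_\mu&=|\xi_\mu|^2-\mu_1|\xi_1|^2-\mu_2|\xi_2|^2.
\end{align*}
The phase $\phi_\mu$ is linear in $\mu$, and
\begin{equation}\label{conj}
(i\partial_t+\Delta)(we^{i\phi_\mu})=ie^{i\phi_\mu}\big(\partial_t-i\Delta+2\xi_\mu\cdot\nabla+iq_\mu\big)w.
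\end{equation}
The three waves are indexed by
$$\mathcal C=\{(1,0),(0,1),(1,1)\}.$$
We have $q_{(1,0)}=q_{(0,1)}=0$ and $q_{(1,1)}=2\xi_1\cdot\xi_2$. Thus $|q_\mu|\lesssim1$ for $\mu\in\mathcal C$.

For $\mu\in\mathcal C$ we next choose smooth envelopes $b_\mu\ge0$, independent of $N$, such that
\begin{equation}\label{env}
\xi_\mu\cdot\nabla b_\mu=0\quad\text{outside }\omega'.
\end{equation}
On the torus take $b_\mu=1$. On $\R^d$ we also require that $b_\mu$ have compact support and be positive on $B$. To construct it, let $x_0\in B$. By \eqref{irr}, both halves of the line $x_0+\R e_\mu$ are dense modulo $\Lambda$, so both meet $\omega'$. Write $x=x_0+re_\mu+y$ with $y\perp e_\mu$, and take a product $\psi(r)\eta(y)$ of nonnegative bump functions with $\psi(0)\eta(0)>0$. Choose $\psi'$ to be supported where the line lies in $\omega'$, and $\eta$ to have small support. This product satisfies \eqref{env}. A finite sum of such products is positive on $B$.

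Let $b(x,\theta)=\sum_{\mu\in\mathcal C}b_\mu(x)e^{i\mu\cdot\theta}$ for $\theta\in(\R/2\pi\Z)^2$, and define
\begin{equation}\label{G}
G(x)=\frac1{(2\pi)^2}\int|b|^{2m}b\,d\theta.
\end{equation}
This is a polynomial in the $b_\mu$ with nonnegative coefficients. Since $(1,0)+(0,1)-(1,1)=0$, it contains the monomial $b_{(1,0)}^{2m-1}b_{(0,1)}b_{(1,1)}$. Hence $G$ has property (1) of Proposition \ref{kick}.

Now let $v$, $z$, $\eps$ be given. Choose $\zeta\in\C$ with $-i\kappa_m|\zeta|^{2m}\zeta=z$, and a nonnegative $\beta\in C_c^\infty(0,\frac12)$ with $\int\beta^p=1$. For $A\ge1$ we set
\begin{equation}\label{a}
\tau=A^{-p},\qquad a(t,x,\theta)=A\,\zeta\,\beta(t/\tau)\,b(x,\theta).
\end{equation}

\subsection{The damped flow}
A \emph{profile} is a function $U(x,\theta)=\sum_{\mu\in\Z^2}U_\mu(x)e^{i\mu\cdot\theta}$. We use the norms
$$\|U\|_{X^\sigma}=\sum_\mu(1+|\mu|)^s\|U_\mu\|_{H^\sigma},$$
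in which the weight does not depend on $\sigma$. The weight is submultiplicative. The usual product estimates in Sobolev spaces therefore give
\begin{align}
\|f(U)-f(U')\|_{X^\sigma}&\lesssim(1+\|U\|_{X^s}+\|U'\|_{X^s})^{p-1}\|U-U'\|_{X^\sigma},\quad\sigma\in\{0,s\},\label{lip}\\
\|f(U)\|_{X^J}&\lesssim(1+\|U\|_{X^s})^{p-1}\|U\|_{X^J}.\label{tame}
\end{align}

We damp the harmonics in the finite set
$$\mathcal D=\{\mu:0<|\mu|\le p^{J+1}\},$$
which contains $\mathcal C$. Let $\cL$ be the operator on profiles that acts on $U_\mu$ by
$$\cL_\mu=i\Delta-2\xi_\mu\cdot\nabla-iq_\mu-N\chi\,\mathbf 1_{\mathcal D}(\mu).$$
For $\mu\notin\mathcal D$, the operator $e^{t\cL_\mu}$ is unitary on every $H^\sigma$.

For $\mu\in\mathcal D$ we use a weight that spreads the damping over all of $M$. Let $\chi_0$ be a real $\Lambda$-periodic trigonometric polynomial with mean $3$ and $|\chi-\chi_0|\le1$. By \eqref{irr} there is a real trigonometric polynomial $\rho_\mu$ with $2e_\mu\cdot\nabla\rho_\mu=\chi_0-3$. Then $\chi-2e_\mu\cdot\nabla\rho_\mu\ge2$. By \eqref{xi}, for large $N$,
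$$N\chi-2\xi_\mu\cdot\nabla\rho_\mu\ge N\qquad(\mu\in\mathcal D).$$
If $\partial_tw=\cL_\mu w+F$, integration by parts gives
\begin{align*}
\frac12\frac d{dt}\|e^{\rho_\mu}w\|^2={}&-\int(N\chi-2\xi_\mu\cdot\nabla\rho_\mu)e^{2\rho_\mu}|w|^2\\
&+\operatorname{Re}\int e^{2\rho_\mu}\bar w\,(F-2i\nabla\rho_\mu\cdot\nabla w).
\end{align*}
This identity and its unweighted version imply
\begin{align}
\frac d{dt}\|e^{\rho_\mu}w\|&\le-N\|e^{\rho_\mu}w\|+C\|\nabla w\|+C\|F\|,\label{wt}\\
\frac d{dt}\|w\|&\le\|F\|.\label{unwt}
\end{align}

\begin{lem}\label{flow}
For large $N$ and $0\le t\le1$ we have
\begin{align}
\|e^{t\cL}U\|_{X^\sigma}&\le C_0\|U\|_{X^\sigma},&&\sigma\in\{0,s,J\},\label{bdd}\\
\|e^{t\cL_\mu}w\|_{H^J}&\le C_0(e^{-Nt/2}+N^{-1})\|w\|_{H^{J+1}},&&\mu\in\mathcal D,\label{dec}
\end{align}
where $C_0$ is independent of $N$ and $A$.
\end{lem}

\begin{proof}
Let $\mu\in\mathcal D$, let $w$ be a smooth solution of $\partial_tw=\cL_\mu w$, and let $n\in\{J-1,J\}$. Put
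$$y_j=\sum_{|\alpha|=j}\|e^{\rho_\mu}\partial^\alpha w\|\quad(0\le j\le n),\qquad y_{n+1}=\sum_{|\alpha|=n+1}\|\partial^\alpha w\|.$$
The function $\partial^\alpha w$ solves the same equation with source $-N[\partial^\alpha,\chi]w$. By \eqref{wt} and \eqref{unwt},
$$y_j'\le-Ny_j+CN\sum_{l<j}y_l+Cy_{j+1}\quad(j\le n),\qquad y_{n+1}'\le CN\sum_{l\le n}y_l.$$
Let $Y=\sum_{j\le n}\delta^jy_j$, where $\delta>0$ is small and independent of $N$. For large $N$ we obtain
$$Y'\le-\tfrac N2Y+C_1y_{n+1},\qquad y_{n+1}'\le C_1NY.$$
Hence $(y_{n+1}+2C_1Y)'\le2C_1^2y_{n+1}$, and $e^{t\cL_\mu}$ is bounded on $H^{n+1}$ uniformly in $N$. It is a contraction on $L^2$, so \eqref{bdd} follows by interpolation. The inequality for $Y$ with $n=J$ then gives \eqref{dec}.
\end{proof}

\subsection{Construction of the trajectory}
Define the profile $g$ by $g_\mu=(\partial_t-i\Delta+iq_\mu)a_\mu$. Its harmonics lie in $\mathcal C$, and for fixed $A$ it is bounded in $X^{J+1}$ uniformly in $N$. By \eqref{dec},
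\begin{equation}\label{g}
\Big\|\int_0^te^{(t-t')\cL}g(t')\,dt'\Big\|_{X^J}\le\frac{C_A}N,\qquad0\le t\le\tau.
\end{equation}
Let $w\in H^s$ satisfy $\|w\|_{H^s}\le\|v\|_{H^s}$, and regard it as a profile independent of $\theta$. We solve
\begin{equation}\label{V}
\partial_tV=\cL V-if(a+V)-g,\qquad V(0)=w
\end{equation}
on $[0,\tau]$.

By \eqref{a}, $\tau\|f(a)\|_{X^s}\le C_2$ with $C_2$ independent of $A$. Put $R=C_0(\|v\|_{H^s}+C_2)+2$. If $V,V'$ have norm at most $R$ in $X^s$, then \eqref{lip} gives
\begin{equation}\label{small}
\tau\|f(a+V)-f(a+V')\|_{X^\sigma}\le\frac{C_R}A\|V-V'\|_{X^\sigma},\qquad\sigma\in\{0,s\}.
\end{equation}
Take $A$ so large that $C_0C_R/A\le1/R$, and then $N$ so large that $C_A/N\le1$. Since $R\ge2$, the Duhamel map of \eqref{V} is a contraction of the ball of radius $R$ in $C([0,\tau];X^s)$. We denote its fixed point by $V[w]$. By \eqref{bdd} and \eqref{small},
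\begin{equation}\label{diff}
\sup_{[0,\tau]}\|V[w]-V[w']\|_{X^\sigma}\le2C_0\|w-w'\|_{H^\sigma},\qquad\sigma\in\{0,s\}.
\end{equation}
If $w\in H^J$, then \eqref{tame}, \eqref{bdd}, \eqref{g} and Gronwall's inequality show that this regularity persists, with
\begin{equation}\label{high}
\sup_{[0,\tau]}\|V[w]\|_{X^J}\le C_A(1+\|w\|_{H^J}).
\end{equation}

With $V=V[v]$ we now define
$$u(t,x)=\sum_\mu(a_\mu+V_\mu)(t,x)\,e^{i\phi_\mu}.$$
Since $|\xi_\mu|\lesssim N|\mu|$, every profile satisfies
\begin{equation}\label{trace}
\Big\|\sum_\mu U_\mu e^{i\phi_\mu}\Big\|_{H^s}\lesssim\|U\|_{X^s}+N^s\|U\|_{X^0}.
\end{equation}
Thus $u\in C([0,\tau];H^s)$ and $u(0)=v$. The substitution of $e^{i\phi_\mu}$ for $e^{i\mu\cdot\theta}$ respects products and complex conjugation. Hence, by \eqref{conj} and \eqref{V}, $u$ solves \eqref{nls} with
$$h=\sum_{\mu\in\mathcal D}\big(2i\xi_\mu\cdot\nabla a_\mu-iN\chi V_\mu\big)e^{i\phi_\mu}.$$
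This control belongs to $C([0,\tau];H^s)$, and by \eqref{env} it vanishes outside $\omega'$.

Write $V[w]=V_0[w]+W[w]$, where $V_0$ is the harmonic $\mu=0$. Since $a(\tau)=0$, \eqref{trace} gives
\begin{equation}\label{split}
\|u(\tau)-V_0[v](\tau)\|_{H^s}\lesssim\|W[v](\tau)\|_{X^s}+N^s\|W[v](\tau)\|_{X^0}.
\end{equation}

\subsection{Analysis of $V_0$}
We have $\cL_0=i\Delta$ and $g_0=0$. Therefore
$$V_0[v](\tau)=e^{i\tau\Delta}v-i\int_0^\tau e^{i(\tau-t)\Delta}\big(f(a+V)\big)_0\,dt.$$
By \eqref{small}, replacing $f(a+V)$ by $f(a)$ changes the integral by $O(1/A)$ in $H^s$. By \eqref{G} and \eqref{a},
$$-i\big(f(a)\big)_0=\tau^{-1}\beta(t/\tau)^p\,zG+O(A^{p-2})\qquad\text{in }H^s.$$
The group $e^{it\Delta}$ is strongly continuous on $H^s$, and $\tau\to0$ as $A\to\infty$. We can therefore fix $A$ so that $\tau<\eps$ and, for all large $N$,
\begin{equation}\label{zero}
\|V_0[v](\tau)-v-zG\|_{H^s}<\eps/2.
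\end{equation}
From now on constants may depend on $A$.

\subsection{Analysis of $W$}\label{harm}
We first consider regular data.

\begin{lem}\label{decay}
For all large $N$ and all $w\in H^J$ with $\|w\|_{H^s}\le\|v\|_{H^s}$,
$$\|W[w](\tau)\|_{X^0}\lesssim N^{-J}(1+\|w\|_{H^J}).$$
The implicit constant and the threshold for $N$ do not depend on $w$.
\end{lem}

\begin{proof}
Write $V=V[w]$, $F=f(a+V)$ and $E=1+\|w\|_{H^J}$. Recall that $a+V$ is bounded in $X^s$ independently of $w$ and $N$.

\emph{Step 1: the damped harmonics.} For $\mathcal I\subset\mathcal D$ put
$$Y_{\mathcal I}=\sum_{\mu\in\mathcal I}(1+|\mu|)^s\|e^{\rho_\mu}V_\mu\|.$$
For every $\eta>0$ we have
$$\|\nabla V_\mu\|\le\eta N\|V_\mu\|+(\eta N)^{1-J}\|V_\mu\|_{H^J}.$$
Insert this in \eqref{wt} with a small fixed $\eta$, and use \eqref{high}. The result is
\begin{equation}\label{Y}
Y_{\mathcal I}'\le-\frac N2Y_{\mathcal I}+C\sum_{\mu\in\mathcal I}(1+|\mu|)^s\big(\|F_\mu\|+\|g_\mu\|\big)+CN^{1-J}E.
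\end{equation}

\emph{Step 2: the undamped harmonics.} For $0\le j\le J+1$ let $W_j$ be the part of $V$ with $|\mu|>p^j$, and put
$$M_j(t)=\sup_{[0,t]}\|W_j\|_{X^0}.$$
Let $j\ge1$. The harmonics of $a+V-W_{j-1}$ satisfy $|\mu|\le p^{j-1}$. Since $f$ has degree $p$, those of $f(a+V-W_{j-1})$ satisfy $|\mu|\le p^j$. Hence \eqref{lip} gives
\begin{equation}\label{chain}
\sum_{|\mu|>p^j}(1+|\mu|)^s\|F_\mu\|\le\|f(a+V)-f(a+V-W_{j-1})\|_{X^0}\lesssim\|W_{j-1}\|_{X^0}.
\end{equation}
For $1\le j\le J$ apply \eqref{Y} with $\mathcal I=\{p^j<|\mu|\le p^{J+1}\}$. On this set $g_\mu=0$ and $V_\mu(0)=0$. Integrating and using \eqref{chain}, we find
$$M_j(t)\le M_{J+1}(t)+CN^{-1}M_{j-1}(t)+CN^{-J}E.$$
Since $M_0\le R$, these $J$ inequalities together give
$$M_J(t)\lesssim M_{J+1}(t)+N^{-J}E.$$
On the harmonics with $|\mu|>p^{J+1}$ the linear flow is unitary and the initial data vanish. So \eqref{chain} with $j=J+1$ yields
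$$M_{J+1}(t)\lesssim\int_0^tM_J(t')\,dt'.$$
By Gronwall's inequality,
\begin{equation}\label{far}
M_{J+1}(\tau)\lesssim N^{-J}E.
\end{equation}

\emph{Step 3: after the waves are switched off.} On $[\tau/2,\tau]$ we have $a=g=0$. Since $f(V_0)$ does not depend on $\theta$, \eqref{lip} and \eqref{far} give
$$\sum_{\mu\ne0}(1+|\mu|)^s\|F_\mu\|\le\|f(V)-f(V_0)\|_{X^0}\lesssim\|W\|_{X^0}\lesssim Y_{\mathcal D}+N^{-J}E.$$
For large $N$, \eqref{Y} with $\mathcal I=\mathcal D$ therefore becomes
$$Y_{\mathcal D}'\le-\frac N4Y_{\mathcal D}+CN^{1-J}E\qquad\text{on }[\tau/2,\tau].$$
Since $Y_{\mathcal D}(\tau/2)\lesssim1$, we get $Y_{\mathcal D}(\tau)\lesssim e^{-N\tau/8}+N^{-J}E$. Together with \eqref{far}, this proves the lemma.
\end{proof}

We return to the datum $v\in H^s$. By \eqref{diff} and Lemma \ref{decay} with $w=\Pi_Nv$,
$$N^s\|W[v](\tau)\|_{X^0}\lesssim N^s\|v-\Pi_Nv\|+N^{s-J}\big(1+\|\Pi_Nv\|_{H^J}\big).$$
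Since $J>s$, the right side tends to $0$ as $N\to\infty$, by dominated convergence on the Fourier side.

Next fix $\lambda\ge1$. As $N\to\infty$, the profile $W[\Pi_\lambda v](\tau)$ tends to $0$ in $X^0$ by Lemma \ref{decay}, and it stays bounded in $X^J$ by \eqref{high}. By interpolation it tends to $0$ in $X^s$. Hence \eqref{diff} gives
$$\limsup_{N\to\infty}\|W[v](\tau)\|_{X^s}\le2C_0\|v-\Pi_\lambda v\|_{H^s}.$$
Letting $\lambda\to\infty$, we see that the left side is $0$.

Thus the right side of \eqref{split} tends to $0$. In view of \eqref{zero}, Proposition \ref{kick} follows by taking $N$ large. \qed

\subsection{Conclusion}\label{end}
Let $\mathcal A$ be the set of all $w\in H^s$ with the following property: for every $v\in H^s$ and every $\eps>0$, some trajectory of duration less than $\eps$ starts at $v$ and ends within $\eps$ of $v+w$ in $H^s$. This set is closed. It is also closed under addition, because $v$ is arbitrary and trajectories can be concatenated.

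We claim that $zGe^{ik\cdot x}\in\mathcal A$ for all $z\in\C$, where $k\in\Lambda^*$ on the torus and $k\in\R^d$ on $\R^d$. Let $\tilde u$ be the trajectory given by Proposition \ref{kick} for the datum $e^{-ik\cdot x}v$, and let $\tilde h$ be its control. By Galilean invariance,
$$u(t,x)=e^{i(k\cdot x-|k|^2t)}\tilde u(t,x-2kt)$$
solves the equation with control $e^{i(k\cdot x-|k|^2t)}\tilde h(t,x-2kt)$. If $\eps$ is small, this control vanishes outside $\omega$, by the choice of $\omega'$. We have $u(0)=v$. Translations are strongly continuous on $H^s$, so $u(\tau)\to v+zGe^{ik\cdot x}$ in $H^s$ as $\eps\to0$. This proves the claim.

On the torus it follows that $\mathcal A$ contains all trigonometric polynomials. On $\R^d$, let $w\in C_c^\infty$ and choose the ball $B$ to contain its support. Then $w/G$, extended by zero, belongs to $C_c^\infty$. Expand it in a Fourier series on a cube that contains the support of $G$ in its interior. The partial sums, multiplied by $G$, belong to $\mathcal A$ and converge to $w$ in $H^s$. In both cases we conclude that
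$$\mathcal A=H^s(M).$$

In particular $-u_0\in\mathcal A$. So in time less than $T/4$ we can steer $u_0$ into the ball of radius $\delta(T/4)$ from Lemma \ref{local}. We then reach $0$ in a further time $T/4$, and stay there until time $T/2$.

Finally, the map $u(t)\mapsto\overline{u(T-t)}$ takes trajectories of the equation with coefficients $\bar\kappa_j$ to trajectories of \eqref{nls}. Applying the previous paragraph to that equation and the datum $\bar u_1$, we obtain a trajectory of \eqref{nls} on $[T/2,T]$ from $0$ to $u_1$. Concatenating the two trajectories proves Theorem \ref{main}. \qed

\begin{thebibliography}{99}

\bibitem{AS} A. Agrachev and A. Sarychev, \emph{Navier--Stokes equations: controllability by means of low modes forcing}, J. Math. Fluid Mech. 7 (2005).

\bibitem{AM} N. Anantharaman and F. Maci\`a, \emph{Semiclassical measures for the Schr\"odinger equation on the torus}, J. Eur. Math. Soc. 16 (2014).

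\bibitem{BS} J. Bona and R. Smith, \emph{The initial-value problem for the Korteweg--de Vries equation}, Philos. Trans. Roy. Soc. London Ser. A 278 (1975).

\bibitem{BP} J. Bourgain and N. Pavlovi\'c, \emph{Ill-posedness of the Navier--Stokes equations in a critical space in 3D}, J. Funct. Anal. 255 (2008).

\bibitem{BZ} N. Burq and M. Zworski, \emph{Control for Schr\"odinger operators on tori}, Math. Res. Lett. 19 (2012).

\bibitem{CDS} R. Carles, E. Dumas and C. Sparber, \emph{Geometric optics and instability for NLS and Davey--Stewartson models}, J. Eur. Math. Soc. 14 (2012).

\bibitem{Co} J.-M. Coron, \emph{Control and Nonlinearity}, Amer. Math. Soc., 2007.

\bibitem{CXZ} J.-M. Coron, S. Xiang and P. Zhang, \emph{On the global approximate controllability in small time of semiclassical 1-D Schr\"odinger equations between two states with positive quantum densities}, J. Differential Equations 345 (2023).

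\bibitem{DGL} B. Dehman, P. G\'erard and G. Lebeau, \emph{Stabilization and control for the nonlinear Schr\"odinger equation on a compact surface}, Math. Z. 254 (2006).

\bibitem{DN} A. Duca and V. Nersesyan, \emph{Bilinear control and growth of Sobolev norms for the nonlinear Schr\"odinger equation}, J. Eur. Math. Soc. 27 (2025).

\bibitem{ILT} R. Illner, H. Lange and H. Teismann, \emph{A note on the exact internal control of nonlinear Schr\"odinger equations}, CRM Proc. Lecture Notes 33 (2003).

\bibitem{Ja} S. Jaffard, \emph{Contr\^ole interne exact des vibrations d'une plaque rectangulaire}, Portugal. Math. 47 (1990).

\bibitem{JMR} J.-L. Joly, G. M\'etivier and J. Rauch, \emph{Coherent and focusing multidimensional nonlinear geometric optics}, Ann. Sci. \'Ecole Norm. Sup. 28 (1995).

\bibitem{Ka} J.-P. Kahane, \emph{Pseudo-p\'eriodicit\'e et s\'eries de Fourier lacunaires}, Ann. Sci. \'Ecole Norm. Sup. 79 (1962).

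\bibitem{Ko} V. Komornik, \emph{On the exact internal controllability of a Petrowsky system}, J. Math. Pures Appl. 71 (1992).

\bibitem{L1} C. Laurent, \emph{Global controllability and stabilization for the nonlinear Schr\"odinger equation on an interval}, ESAIM Control Optim. Calc. Var. 16 (2010).

\bibitem{L2} C. Laurent, \emph{Global controllability and stabilization for the nonlinear Schr\"odinger equation on some compact manifolds of dimension 3}, SIAM J. Math. Anal. 42 (2010).

\bibitem{L3} C. Laurent, \emph{Internal control of the Schr\"odinger equation}, Math. Control Relat. Fields 4 (2014).

\bibitem{Le} G. Lebeau, \emph{Contr\^ole de l'\'equation de Schr\"odinger}, J. Math. Pures Appl. 71 (1992).

\bibitem{Ma} G. A. Margulis, \emph{On the action of unipotent groups in the space of lattices}, Mat. Sb. 86 (1971).

\bibitem{RZ1} L. Rosier and B.-Y. Zhang, \emph{Exact boundary controllability of the nonlinear Schr\"odinger equation}, J. Differential Equations 246 (2009).

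\bibitem{RZ2} L. Rosier and B.-Y. Zhang, \emph{Control and stabilization of the nonlinear Schr\"odinger equation on rectangles}, Math. Models Methods Appl. Sci. 20 (2010).

\bibitem{Sa} A. Sarychev, \emph{Controllability of the cubic Schroedinger equation via a low-dimensional source term}, Math. Control Relat. Fields 2 (2012).

\bibitem{Ta} M. T\"aufer, \emph{Controllability of the Schr\"odinger equation on unbounded domains without geometric control condition}, ESAIM Control Optim. Calc. Var. 29 (2023).

\bibitem{TW} M. Tucsnak and G. Weiss, \emph{Observation and Control for Operator Semigroups}, Birkh\"auser, 2009.

\end{thebibliography}

\end{document}
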